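# The Erdős–Sós forbidden intersection problem for every size of the ground set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if $k\ge Ct^3\log t$, then for every $n$, each largest family of $k$-subsets of $[n]$ with no intersection of size exactly $t-1$ is $t$-intersecting. This settles the case $k/n\approx1/2$ left open by Ellis, Keller and Lifshitz. When $k/n$ lies in a fixed closed subinterval of $(0,1/2)$, we obtain the same exact result for all $t\le cn$.

## 1. Introduction

Let $k\ge t\ge2$. A family $\mathcal F\subseteq\binom{[n]}k$ is *$t$-intersecting* if $|A\cap B|\ge t$ for all $A,B\in\mathcal F$. It is *avoiding* if $|A\cap B|\ne t-1$ for all $A,B\in\mathcal F$. Let $f=f(n,k,t)$ and $g=g(n,k,t)$ be the respective maximum sizes, so that $g\ge f$.

Ahlswede and Khachatrian [2] determined $f$ and its extremal families. For $n>2k-t$, the maximum is attained by one of the families $\{A:|A\cap[t+2r]|\ge t+r\}$. Erdős and Sós asked in 1971 for the value of $g$. The main ranges in which $g=f$ was known are:

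- $k\ge2t$ and $n\ge n_0(k,t)$ (Frankl and Füredi [5]);
- $C(t)\le k\le n/C(t)$ (Keller and Lifshitz [9]);
- $\zeta n<k<(1/2-\zeta)n$ and $n\ge n_0(t,\zeta)$ (Ellis, Keller and Lifshitz [3]);
- $n=\lceil k^a\rceil$ and $t=\lceil k^b\rceil$, for fixed $0<b<1/2$, $a>1+2b$ and large $k$ (Kupavskii and Zakharov [11]);
- $t=2$ and $3k-3\le n\le k^2-k+1$ (Linz [12]).

Ellis, Keller and Lifshitz [3, Section 6] leave the case $k/n\approx1/2$ as an open problem, already for fixed $t$. When $k$ and $t$ are both linear in $n$, the theorems of Frankl–Wilson [7] and Frankl–Rödl [6] give upper bounds on $g$, but not its exact value in general.

Call $(n,k,t)$ **rigid** if every avoiding family of size at least $f$ is $t$-intersecting. In that case $g=f$, and the two problems have the same extremal families.

**Theorem 1.** There is an absolute constant $C$ such that, if $k\ge Ct^3\log t$, then $(n,k,t)$ is rigid for every $n\ge k$.

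We deduce this from a more detailed statement. Throughout, $s=n-2k$.

**Theorem 2.** There is an absolute constant $C_0$ such that, for $n\ge2k$, the triple $(n,k,t)$ is rigid in each of the following cases:

- **(a)** $k\ge C_0t^2$ and $s\le10^{-4}k/t$;
- **(b)** $ks^2/n^2\ge C_0t\log(n/t)$ and $n\le k^2/(8t)$;
- **(c)** $ks^2/n^2\ge C_0t\log(n/t)$ and $n\ge C_0tk$;
- **(d)** $k\ge C_0t^3\log k$ and $n\ge k^{20t^2}$.

**Corollary 3.**

1. For each $t$ there is $n_0(t)$ such that $(n,k,t)$ is rigid whenever $n\ge n_0(t)$ and $2t\le k\le n$.
2. For each $\zeta>0$ there is $c>0$ such that $(n,k,t)$ is rigid whenever $\zeta n\le k\le(1/2-\zeta)n$ and $t\le cn$.

Part 1 follows from Theorem 1, using [5] for the finitely many remaining $k$. In the range of [5], the extremal families consist of all $k$-sets containing a fixed $t$-set, and the hypothesis $k\ge2t$ is necessary. Part 2 follows from (b).

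In the parametrisation of [11], parts (b) and (c) cover every $a>1$ when $b<1/2$, and every $a>1+b$ when $b<1$. We do not settle all triples: for $k<Ct^3\log t$ we obtain only the ranges in Theorem 2.

**Method.** We start from an idea of Jiang and Yang [8] for binary codes. A forbidden distance cannot be crossed by small steps, so a code splits into components that are pairwise entirely near or entirely far. Components with a far partner have large, disjoint neighbourhoods, and a near-extremal code has no room for these.

In [8] the lack of room follows from Harper's theorem, because the extremal codes are balls. The Ahlswede–Khachatrian families are not in general isoperimetric minimisers, so we use a random compression instead (Section 3). We also strengthen the neighbourhood expansion from linear to exponential (Lemma 5).

**Notation.** For $\mathcal U\subseteq2^{[n]}$, write $\mathcal U_j=\mathcal U\cap\binom{[n]}j$ and $\mu_j(\mathcal U)=|\mathcal U_j|/\binom nj$. Let $\mathcal U^\uparrow$ be the family of supersets of members of $\mathcal U$. An *up-set* is a family with $\mathcal U=\mathcal U^\uparrow$. We write $X+y$ for $X\cup\{y\}$, and put
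$$\alpha=f\Big/\binom nk,\qquad \Sigma=\binom{n-t}{k-t}.$$
We always take $C_0$ sufficiently large, so $k/t$ is large in every case of Theorem 2. In particular, $\alpha\ge\Sigma/\binom nk\ge(k/2n)^t$.

We use a standard consequence of Lovász's form of the Kruskal–Katona theorem.

**(KK)** If a family has density $\beta>0$ in $\binom Vb$ and $0\le a\le b$, then the $a$-subsets of its members have density at least $\beta^{a/b}$ in $\binom Va$.

## 2. Far pairs force expansion

Let $\mathcal F$ be avoiding. Call $A,B\in\mathcal F$ *far* if $|A\cap B|\le t-2$. Let $\mathcal P$ consist of the members having a far partner, and put
$$\mathcal S=\mathcal F\setminus\mathcal P,\qquad \mathcal H=\mathcal F^\uparrow\setminus\mathcal S^\uparrow .$$
Every set in $\mathcal S^\uparrow$ meets every member of $\mathcal F$ in at least $t$ points. In all proofs of rigidity we assume $|\mathcal F|\ge f$, so that
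$$f-|\mathcal S|\le|\mathcal P|, \tag{1}$$
and we must show that $\mathcal P=\varnothing$.

The first lemma adapts the component argument of [8].

**Lemma 4.** If $\mathcal Q\subseteq\mathcal P$, then $|(\mathcal Q^\uparrow\setminus\mathcal S^\uparrow)_{k+1}|\ge \frac{k}{2t}|\mathcal Q|$.

*Proof.* Join two members of $\mathcal F$ when they share $k-1$ points. For fixed $B\in\mathcal F$, the quantity $|A\cap B|$ changes by at most one along an edge and never equals $t-1$. So for each component meeting $\mathcal P$ we can fix one $B\in\mathcal F$ that is far from the whole component.

Let $A\in\mathcal Q$, and let $B$ be the set fixed for its component. There are at least $k/2$ choices of $y\in B\setminus A$. Each gives a set $X=A+y$ with $|X\cap B|\le t-1$, so $X\notin\mathcal S^\uparrow$.

All members of $\mathcal F$ contained in $X$ lie in one component, so $X$ determines $B$. Since $y\in X\cap B$, each $X$ arises at most $t-1$ times. ∎

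**Lemma 5.** Let $j$ be a positive even integer with $j\le ks^2/(400n^2)$, where $s>0$. There is $\mathcal W\subseteq\mathcal P$ such that $\mathcal F\setminus\mathcal W$ is $t$-intersecting and
$$\mu_k(\mathcal W)\le(2ek/t)^t\,5^{-j}\,\mu_{k+j}(\mathcal H).$$

*Proof.* Put $K=k+j$, and note that $j\le\min(k,s)/400$. We eliminate the intersection sizes $i=t-2,\dots,0$ in turn.

At stage $i$, the current subfamily $\mathcal F'$ has no intersection of size $i+1$. Take a maximal matching in the graph on $\mathcal F'$ whose edges are the pairs with intersection size $i$. Delete its vertex set $\mathcal W^i$. No intersection of size $i$ remains. We now bound $|\mathcal W^i|$, assuming it is nonzero.

For $I\subseteq Y\subseteq[n]$, let $U(I,Y)$ be the set of points of $Y$ lying in no $A'\in\mathcal F'$ with $I\subseteq A'\subseteq Y$.

Choose $A\in\mathcal W^i$ uniformly. Let $B$ be its partner in the matching, and let $I=A\cap B$. Choose uniformly an ordered pair of $j$-sets $R,R'\subseteq[n]\setminus(A\cup B)$ having exactly one common point $x$. Put $Y=A\cup R$ and $Y'=B\cup R'$, so that $Y\cap Y'=I+x$.

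If $x$ belonged to neither $U(I,Y)$ nor $U(I,Y')$, two members of $\mathcal F'$ would intersect exactly in $I+x$. This is impossible. By symmetry,
$$\Pr[x\in U(I,Y)]\ge1/2.$$
Given $A$ and $R$, the point $x$ is uniform in $R$, and $U(I,Y)\subseteq R$. Hence $\mathbb E|U(I,Y)|\ge j/2$. As $|U(I,Y)|$ is an integer at most $j$, it is at least $j/2$ with probability at least $1/j$.

There are therefore at least $|\mathcal W^i|\binom sj/j$ pairs $(A,Y)$ with $|U(I,Y)|\ge j/2$. In each of them $Y\in\mathcal H_K$, because $|Y\cap B|=i<t$. Given $Y$ and $I$, the set $A$ lies inside $Y\setminus U(I,Y)$. Thus
$$\frac{|\mathcal W^i|}{j}\binom sj\le|\mathcal H_K|\binom Ki\binom{K-j/2}{k}.$$
Using $\binom nK\binom Kk=\binom nk\binom{n-k}j$, we obtain
$$\mu_k(\mathcal W^i)\le j\binom Ki\cdot\frac{\binom{n-k}j}{\binom sj}\cdot\frac{\binom{K-j/2}k}{\binom Kk}\cdot\mu_K(\mathcal H).$$
The first fraction is at most $(2n/s)^j$. The second is at most $(j/K)^{j/2}\le(s/20n)^j$. Now take $\mathcal W=\bigcup_i\mathcal W^i$, and use $j10^{-j}\le5^{-j}$ and $\sum_{i\le t}\binom Ki\le(2ek/t)^t$. ∎

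## 3. Random compression

We next bound $\mathcal H$ from above in terms of $f-|\mathcal S|$.

A *nested pair* consists of up-sets $\mathcal A\subseteq\mathcal B\subseteq2^{[n]}$ that are cross $t$-intersecting: $|A\cap B|\ge t$ for all $A\in\mathcal A$ and $B\in\mathcal B$. An example is $(\mathcal S^\uparrow,\mathcal F^\uparrow)$. Every nested pair satisfies
$$\alpha\,|(\mathcal B\setminus\mathcal A)_k|\le f-|\mathcal A_k|. \tag{2}$$
To see this, let $\mathcal I$ be a randomly permuted maximum $t$-intersecting family. Then $\mathcal A_k\cup(\mathcal I\cap\mathcal B)$ is $t$-intersecting, and taking its expected size gives (2). This is a known inequality for vertex-transitive graphs; see Zhang [14]. If $\mathcal B$ is itself $t$-intersecting, (2) holds without the factor $\alpha$.

To transfer (2) to higher levels, we use a randomised form of the generating-set argument of [2]. Fix $\tau>0$ and an integer $m$ with
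$$t\le m\le n,\qquad m\ge\frac{(t-1)n}{t-1+\tau}. \tag{3}$$
For $m<\ell\le n$, write $N=n-\ell+1$. A *rule* is a choice of numbers $p_\ell(a)\in[0,1]$, for $0\le a<\ell$, such that
$$\begin{aligned}p_\ell(a)+p_\ell(a')&\le1&&\text{if }a+a'=\ell+t-2,\\ 2p_\ell(a)&\le\max\{0,1-\tau/N\}&&\text{if }2a=\ell+t-2.\end{aligned} \tag{4}$$

Given a rule and a nested pair, we perform the following step for $\ell=n,n-1,\dots,m+1$. Before step $\ell$, membership of a set $X$ in either family depends only on its trace $X\cap[\ell]$.

**Shift.** For $y<\ell$, the $(y,\ell)$-shift replaces $\ell$ by $y$ in each member containing $\ell$ but not $y$, unless the resulting set is already present. It is standard that simultaneous shifts preserve level sizes, inclusions, up-sets and cross $t$-intersection [4]. They also preserve dependence only on $[\ell]$. Apply them until both families are stable. For $\mathcal U\in\{\mathcal A,\mathcal B\}$ and $E\subseteq[\ell-1]$, we then have
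$$E+\ell\in\mathcal U\ \Longrightarrow\ E+y\in\mathcal U\quad\text{for all }y\in[\ell-1]\setminus E. \tag{5}$$

**Choose random bits.** Call $E,E'\subseteq[\ell-1]$ *critical* if $E\cup E'=[\ell-1]$ and $|E\cap E'|=t-1$. Their sizes then sum to $\ell+t-2$. We choose bits $\xi(E)$ with $\Pr[\xi(E)=1]=p_\ell(|E|)$, so that no critical pair has both bits equal to $1$.

For two distinct sizes summing to $\ell+t-2$, use two mutually exclusive events, as (4) allows. For the size $a=(\ell+t-2)/2$, choose one uniform point of $[\ell-1]$, and permit $\xi(E)=1$ only if $E$ misses that point. This happens with probability
$$\tfrac12\Big(1-\frac{t-1}{\ell-1}\Big)\ge p_\ell(a),$$
since (3) gives $\tau(\ell-1)\ge(t-1)N$. An independent coin reduces the probability to exactly $p_\ell(a)$. Other sizes are unconstrained.

**Eliminate $\ell$.** Call $E\subseteq[\ell-1]$ *pivotal* for $\mathcal U$ if $E\notin\mathcal U$ and $E+\ell\in\mathcal U$. Replace $\mathcal U$ by the family $\mathcal U'$ of all sets whose trace $E$ on $[\ell-1]$ either belongs to $\mathcal U$, or is pivotal with $\xi(E)=1$. Use the same bits for both families.

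**Lemma 6.** Each step produces a nested pair depending only on $[\ell-1]$. If $\mathcal B$ is $t$-intersecting, so is $\mathcal B'$.

*Proof.* Inclusion is clearly preserved, and (5) shows that both new families are up-sets.

Suppose traces $E\in\mathcal A'$ and $E'\in\mathcal B'$ have $|E\cap E'|<t$. Since $E+\ell\in\mathcal A$ and $E'+\ell\in\mathcal B$, we have $|E\cap E'|=t-1$, and both traces are pivotal. So $\xi(E)=\xi(E')=1$, and the pair is not critical. Hence some $y<\ell$ lies outside $E\cup E'$. By (5), $E+y\in\mathcal A$. This set meets $E'+\ell\in\mathcal B$ in only $t-1$ points, a contradiction.

The same argument applies to $(\mathcal B,\mathcal B)$ when $\mathcal B$ is $t$-intersecting. ∎

The process thus ends with a random nested pair $(\mathcal A^*,\mathcal B^*)$ depending only on $[m]$. In step $\ell$, a pivotal trace $E$ contributes
$$\Big(p_\ell(|E|)-\frac uN\Big)\binom Nu,\qquad u=K-|E|, \tag{6}$$
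to the expected change in $|\mathcal U_K|$. Other traces contribute nothing.

For real $\kappa\ge k$ with $\tau:=n-2\kappa+t-1>0$, define the rule $R(\kappa)$ by taking $p_\ell(a)=(\kappa-a)/N$, truncated to $[0,1]$. It satisfies (4), because $(\kappa-a)+(\kappa-a')=N-\tau$ when $a+a'=\ell+t-2$. By (6), it does not decrease $\mathbb E|\mathcal U_k|$. If $\kappa$ is an integer, it preserves $\mathbb E|\mathcal U_\kappa|$.

**Lemma 7.** If $1\le j\le s/4$ and $ks\ge4tn$, every nested pair satisfies
$$\mu_{k+j}(\mathcal B\setminus\mathcal A)\le2^j\alpha^{-1}\big(\alpha-\mu_k(\mathcal A)\big).$$
If $\mathcal B$ is $t$-intersecting, the factor $\alpha^{-1}$ can be omitted.

*Proof.* Use $R(k+j)$. Here $\tau\ge s/2$, so $m=\lfloor k/2\rfloor$ satisfies (3). For any given trace on $[m]$, the ratio of its probability at level $k+j$ to its probability at level $k$ is at most
$$\binom{k+j}{m}\Big/\binom km=\prod_{i=1}^j\frac{k+i}{k+i-m}\le2^j.$$
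Therefore
$$\mu_{k+j}(\mathcal B\setminus\mathcal A)=\mathbb E\,\mu_{k+j}(\mathcal B^*\setminus\mathcal A^*)\le2^j\,\mathbb E\,\mu_k(\mathcal B^*\setminus\mathcal A^*).$$
Apply (2) to $(\mathcal A^*,\mathcal B^*)$, and use $\mathbb E|\mathcal A^*_k|\ge|\mathcal A_k|$. ∎

## 4. Near the middle layer: Theorem 2(a)

Assume the hypotheses of (a). We first show that
$$\alpha\ge1/3. \tag{7}$$
Choose $M\in\{10^4t^2,10^4t^2+1\}$ with $M\equiv t\pmod2$. For a uniform $k$-set $A$, let $Z=|A\cap[M]|$. The sets with $Z\ge(M+t)/2$ form a $t$-intersecting family. We have
$$\mathbb EZ=\frac M2-\frac{Ms}{2n}\ge\frac{M-t}2,\qquad \operatorname{Var}Z\ge\frac M{10}\ge(30t)^2.$$
A hypergeometric variable is distributed as a sum of independent Bernoulli variables [13]. The Berry–Esseen theorem therefore gives $\Pr[Z\ge\mathbb EZ+t]\ge\frac12-\frac1{30}-\frac1{30t}>\frac13$, proving (7).

The case $n=2k$ needs an additional lemma.

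**Lemma 8.** Let $n=2k$. Suppose $\mathcal T\subseteq\binom{[n]}k$ is $t$-intersecting and all its members meet a set $J$ with $|J|\le k/100$. Then $f-|\mathcal T|\ge2^{k/10}$.

*Proof.* By (7) we may assume $|\mathcal T|\ge f/2$. Relabel so that $J$ is a final segment of $[n]$. The complements of the members of $\mathcal T$ form a $t$-intersecting family of $k$-sets, none containing $J$. Let $\mathcal A=\mathcal B$ be the up-set they generate. Use $R(k+\frac14)$. Since $\tau=t-\frac32\ge(t-1)/2$, we may take $m=\lceil2n/3\rceil$.

Let $c(\mathcal A)$ count the members of $\mathcal A_k$ containing $J$, and put
$$\Phi(\mathcal A)=|\mathcal A_k|-\frac{c(\mathcal A)}{4n}.$$
Initially $\Phi=|\mathcal T|$. Shifts do not increase $c$, because $J$ is a final segment.

Consider a pivotal trace $E$ with $u=k-|E|$. If $0\le u<N$, it contributes $\binom Nu/(4N)$ to the expected change in $|\mathcal A_k|$, and at most $\binom Nu$ to the change in $c$. For other $u$ it changes nothing at level $k$. So $\mathbb E\Phi$ never decreases, and some outcome has $\Phi(\mathcal A^*)\ge|\mathcal T|$. For this outcome,
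$$c(\mathcal A^*)\le4n(f-|\mathcal T|),\qquad \mu_k(\mathcal A^*)\ge1/6.$$

We have $n-m=\lfloor2k/3\rfloor$. By Chebyshev's inequality, some $A\in\mathcal A_k^*$ has both $v=|A\setminus[m]|$ and $n-m-v$ at least $0.3k$. All $k$-sets with the same trace on $[m]$ belong to $\mathcal A^*$. Hence
$$c(\mathcal A^*)\ge\binom{n-m-|J|}{v-|J|}\ge2^{0.29k}\ge4n\,2^{k/10}.\qquad∎$$

**A rule mixing two levels.** Put $\varepsilon=1/(1000t)$ and $\sigma=s+t-1\ge1$. Define the weight
$$w(\mathcal U)=|\mathcal U_k|+\varepsilon|\mathcal U_{k+1}|.$$
For $u=k-a$ with $0\le u\le N$, set
$$p_\ell(a)=\frac{u+q_u}N,\qquad q_u=\frac{\varepsilon\binom N{u+1}}{\binom Nu+\varepsilon\binom N{u+1}}=\frac{\varepsilon(N-u)}{u+1+\varepsilon(N-u)}.$$
For other $u$, set $p_\ell(a)=0$.

Among the sets with a given trace of size $a$ on $[\ell-1]$, those containing $\ell$ carry exactly $p_\ell(a)$ times the total weight. So this choice preserves $\mathbb Ew$. By (6), it does not decrease $\mathbb E|\mathcal U_k|$.

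We check (4) with $\tau=(1-2\varepsilon)\sigma$. The equation $a+a'=\ell+t-2$ becomes $u+u'=N-\sigma$. We may assume $0\le u,u'\le N$, since otherwise one of the two probabilities is zero. As $q_u\le(N-u)/(N+1)$,
$$q_u+q_{u'}\le\frac{N+\sigma}{N+1}\le\sigma.$$
This is the first condition. If $u=u'$, then $q_u\le\varepsilon(u+\sigma)/(u+1)\le\varepsilon\sigma$, which gives the second.

**Proof of (a).** Apply this rule to $(\mathcal S^\uparrow,\mathcal F^\uparrow)$, with $m=\lceil(t-1)n/(t-1+\tau)\rceil$. Write
$$\mathcal H^*=\mathcal B^*\setminus\mathcal A^*,\qquad \Delta=f-|\mathcal A_k^*|.$$
By (2) and (7), $|\mathcal H_k^*|\le3\Delta$.

Call a $(k+1)$-set $X$ *short* if $|X\setminus[m]|\le\varepsilon k$. For $v>\varepsilon k$ we have $\binom{n-m}v\le\frac3\varepsilon\binom{n-m}{v-1}$. Comparing trace by trace, $\mathcal H^*_{k+1}$ has at most $\frac3\varepsilon|\mathcal H_k^*|$ members that are not short. We claim it has at most $\Delta$ short members.

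If $s\ge1$, then $\tau\ge t-\frac12$, so
$$m\le\frac n2\Big(1-\frac1{4t}\Big)+1\le k-\frac k{5t}.$$
In this case there are no short sets.

If $s=0$, then $m=\lceil k/(1-\varepsilon)\rceil$. A short $X$ has $|[m]\setminus X|\le3\varepsilon k$, so it differs from $[m]$ in at most $k/500$ points. The number of short sets is thus at most $(1000e)^{k/500}\le2^{k/10}$. Suppose some short $X$ lies in $\mathcal H^*$. Since $\mathcal A^*$ is an up-set depending only on $[m]$ and $X\notin\mathcal A^*$, every member of $\mathcal A^*$ meets $[m]\setminus X$. Lemma 8 gives $\Delta\ge2^{k/10}$, proving the claim.

In every outcome, therefore, $w(\mathcal H^*)\le4|\mathcal H_k^*|+\Delta\le13\Delta$. By Lemma 4 and (1),
$$\frac{\varepsilon k}{2t}|\mathcal P|\le w(\mathcal H)=\mathbb E\,w(\mathcal H^*)\le13(f-|\mathcal S|)\le13|\mathcal P|.$$
Since $k>26000t^2$, we get $\mathcal P=\varnothing$. ∎

## 5. Away from the middle layer: Theorem 2(b) and (c)

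Let $j$ be the largest even integer at most $ks^2/(400n^2)$, and put $L=(4en/t)^t$. The common hypothesis of (b) and (c) gives
$$L^4\le2^j,\qquad 2\le j\le s/4,\qquad ks\ge4tn.$$
Take $\mathcal W$ from Lemma 5. Since $(2ek/t)^t=L(k/2n)^t$, that lemma gives
$$|\mathcal W|\le L\,5^{-j}\,\Sigma\,\mu_{k+j}(\mathcal H). \tag{8}$$

**Proof of (b).** By Lemma 7 and (1), $\mu_{k+j}(\mathcal H)\le2^j|\mathcal P|/f$. Since $\Sigma\le f$, (8) yields
$$|\mathcal W|\le L(2/5)^j|\mathcal P|\le|\mathcal P|/4.$$

Put $\mathcal Q=\mathcal P\setminus\mathcal W$. The up-set $(\mathcal S\cup\mathcal Q)^\uparrow$ is $t$-intersecting. Apply Lemma 4, and then the second form of Lemma 7 at level $k+1$:
$$\frac k{2t}|\mathcal Q|\le|(\mathcal Q^\uparrow\setminus\mathcal S^\uparrow)_{k+1}|\le2\binom n{k+1}\mu_k(\mathcal P)\le\frac{2n}k|\mathcal P|.$$
As $n\le k^2/(8t)$, this gives $|\mathcal Q|\le|\mathcal P|/2$. Hence $|\mathcal P|\le\frac34|\mathcal P|$, so $\mathcal P=\varnothing$. ∎

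**Proof of (c).** By (8), $|\mathcal W|\le4^{-j}\Sigma$. We use the following consequence of the nontrivial-intersection theorem [1]. If $n>(t+1)(k-t+1)$, a $t$-intersecting family with fewer than $t$ points common to all its members has size at most
$$\max\Big\{(t+2)\binom{n-t-1}{k-t-1},\ \ \Sigma-\binom{n-k-1}{k-t}+t\Big\}.$$
Since $n\ge C_0tk$, the first entry is at most $\Sigma/2$. Also $k/1000\le j\le k/400$, so
$$\binom{n-k-1}{k-t}\ge(1-2k/n)^k\,\Sigma\ge2^{-j}\Sigma,\qquad t\le4^{-j}\Sigma.$$
Both entries are therefore less than $(1-4^{-j})\Sigma\le|\mathcal F\setminus\mathcal W|$. So we may assume that every member of $\mathcal F\setminus\mathcal W$ contains $[t]$.

Let $\mathcal O\subseteq\mathcal W$ consist of the members of $\mathcal F$ not containing $[t]$, and suppose $\mathcal O\ne\varnothing$. Each $B\in\mathcal O$ has a $(t-1)$-subset $I\supseteq B\cap[t]$. Since $\binom n{t-1}\le L$, one set $I$ works for at least $|\mathcal O|/L$ members. Put
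$$V=[n]\setminus([t]\cup I),\quad v=|V|,\quad a=k-|[t]\cup I|,\quad b=k-t+1.$$
Let $\beta$ be the density in $\binom Vb$ of the corresponding sets $B\setminus I$. We have
$$\binom vb\ge(k/2n)^{2t}\binom nk\ge L^{-2}\binom nk,\qquad \binom vb\le(2n/k)^t\binom va\le L\binom va.$$
Thus $\beta\le4^{-j}L^2$, and
$$|\mathcal O|\le L^2\beta\binom va\le L^32^{-j}\sqrt\beta\binom va<\sqrt\beta\binom va.$$

Apply (KK) to the complements in $V$ of the sets $B\setminus I$, noting that $a\le(v-b)/2$. At least $\sqrt\beta\binom va$ sets $A'\in\binom Va$ are disjoint from one of the sets $B\setminus I$. For each of them, $[t]\cup I\cup A'$ meets $B$ exactly in $I$, and so is absent from $\mathcal F$.

More than $|\mathcal O|$ of the $k$-sets containing $[t]$ are therefore absent. This gives $|\mathcal F|<\Sigma$, a contradiction. ∎

## 6. Very large ground sets: Theorem 2(d)

This section is a quantitative form of the centre argument of Frankl and Füredi [5], with a closure operator in place of their $\Delta$-systems. See [10] for another quantitative development of that method.

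For each $(t-1)$-set $T$ contained in a member of $\mathcal F$, fix one such member $B(T)$. If $T\subseteq A\in\mathcal F$, the avoiding condition lets us choose
$$\varphi_A(T)\in(A\cap B(T))\setminus T.$$
Call $X\subseteq A$ *closed* if $\varphi_A(T)\in X$ for all $T\in\binom X{t-1}$. Intersections of closed sets are closed, and no closed set has size $t-1$. Let $\operatorname{cl}(X)$ be the least closed superset of $X$. Say that $X$ *generates* $A$ if $\operatorname{cl}(X)=A$.

Generation adds one point at a time, each taken from $B(T)$ for some subset $T$ of the current set. There are at most $k^t$ options at each step, independently of $A$. Hence
$$\text{a given $(k-r)$-set generates at most $k^{tr}$ members of }\mathcal F. \tag{9}$$

**Lemma 9.** Every $A\in\mathcal F$ is generated by a $(k-t)$-subset. If no $(k-t-1)$-subset generates $A$, then some $t$-set $D\subseteq A$ contains all values of $\varphi_A$.

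*Proof.* Let $Z$ be a minimal generating set, and put $D=A\setminus Z$. We may assume $|D|\le t$, since otherwise there is nothing to prove. By minimality, each $X\subseteq Z$ has $\operatorname{cl}(X)=X\cup D(X)$ for some $D(X)\subseteq D$. Moreover, $X$ has a subset $Y$ with $|Y|\le t^2$ and $D(Y)=D(X)$: keep the points used in generating $D(X)$.

Start with $X=Z$ and repeatedly delete such a subset. The sets $D(X)$ decrease, so within $t+1$ steps one of them is unchanged. We obtain disjoint $Y,Y'\subseteq Z$ with
$$D(Y)=D(Y')=D(Y\cup Y')=:D',\qquad |Y'|\ge k-t-(t+1)t^2\ge t.$$
For $X\subseteq Y'$, the set $X\cup D'=\operatorname{cl}(Y\cup X)\cap\operatorname{cl}(Y')$ is closed. It can never have size $t-1$, so $|D'|\ge t$. Thus $D'=D$ and $|Z|=k-t$.

Finally, for every $X\subseteq Z$, the set $X\cup D=\operatorname{cl}(Y\cup X)\cap\operatorname{cl}(Y'\cup X)$ is closed. Taking $X=T\setminus D$ gives $\varphi_A(T)\in D$. ∎

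In the second situation of the lemma, fix such a $D$ and call it the *centre* of $A$. Put $\delta=k^{-10t^2}$ and $\theta=(t-1)/(k-t)$. The hypotheses of (d) give $\theta\le1/2$ and $(\delta/2)^\theta>1/2$. By (9), the number of members without a centre is at most
$$k^{t(t+1)}\binom n{k-t-1}\le\delta\binom n{k-t}.$$

**Step 1: rare centres contribute little.** Let $\mathcal L^D=\{A\setminus D:A\text{ has centre }D\}$ and $d_D=\mu_{k-t}(\mathcal L^D)$.

Suppose $A$ has centre $D$ and $T\in\binom{A\setminus D}{t-1}$. We can list $D$ as $x_1,\dots,x_t$ by taking $x_{i+1}=\varphi_A(T_i)$, where $T_i$ consists of $x_1,\dots,x_i$ and the $t-1-i$ smallest points of $T$. Since $x_{i+1}\in B(T_i)$, each $T$ is compatible with at most $k^t$ centres. By (KK), $\sum_Dd_D^\theta\le k^t$. Therefore
$$\sum_{D:\,d_D<\delta}d_D\le k^t\sqrt\delta.$$

**Step 2: at most one centre has $d_D\ge\delta$.** Suppose $D\ne D'$ both do, and put $h=t-1-|D\cap D'|$. Delete from $\mathcal L^D$ and $\mathcal L^{D'}$ all sets meeting $D\cup D'$. Each family loses density at most $2tk/n\le\delta/4$.

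Call an $h$-set *rich* for one of these families if the family contains at least a $\delta/(4k^t)$ fraction of its $(k-t)$-element supersets. The members containing a non-rich $h$-set have density at most $\binom{k-t}h\delta/(4k^t)\le\delta/4$. By (KK) applied to the other members, the rich sets have density at least $(\delta/2)^\theta>1/2$. So some $Z$ is rich for both families.

Choose $X\supseteq Z$ in the first family. The fraction of $(k-t)$-element supersets of $Z$ meeting $X\setminus Z$ is at most $k^2/(n-t)<\delta/(4k^t)$. So the second family contains some $X'$ with $X\cap X'=Z$. Then $|(D\cup X)\cap(D'\cup X')|=t-1$, a contradiction.

**Step 3: exactness.** Relabel so that every centre other than $[t]$ has $d_D<\delta$. Let $\mathcal O$ consist of the members not containing $[t]$, and put $\eta=|\mathcal O|/\Sigma$. Since $\binom n{k-t}\le2\Sigma$,
$$\eta\le2(\delta+k^t\sqrt\delta)\le k^{-4t^2}.$$
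As $|\mathcal F|\ge\Sigma$, at most $\eta\Sigma$ of the $k$-sets containing $[t]$ are absent from $\mathcal F$.

For $0\le h<t$, call an $h$-set $Z\subseteq[n]\setminus[t]$ *bad* if at least half of the $k$-sets containing $[t]\cup Z$ are absent. By averaging, the bad $h$-sets have density at most $2\eta$. In particular, $\varnothing$ is not bad.

Let $B\in\mathcal O$ and $h=t-1-|B\cap[t]|$. Every $h$-subset $Z$ of $B\setminus[t]$ is bad. Indeed, all but a $k^2/(n-2t)$ fraction of the $k$-sets containing $[t]\cup Z$ meet $B$ in exactly $t-1$ points. It follows that $h\ge1$.

A $(k-t)$-subset of $B$ has at least $k-2t\ge2h$ points outside $[t]$, and all $h$-subsets of these points are bad. Fix $h$ and the trace on $[t]$. By (KK), there are at most $(2\eta)^2\Sigma$ such $(k-t)$-sets. So the members of $\mathcal O$ have at most $t2^t(2\eta)^2\Sigma$ distinct $(k-t)$-subsets in total. Lemma 9 and (9) now give
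$$\eta\le4t2^tk^{t^2}\eta^2.$$
Since $\eta\le k^{-4t^2}$, this forces $\eta=0$. Every member of $\mathcal F$ contains $[t]$. ∎

## 7. Proof of Theorem 1

If $n\le2k-t+1$, any two $k$-sets share at least $t-1$ points, so every avoiding family is $t$-intersecting.

If $2k-t+2\le n<2k$, complementation gives the equivalent problem with $k'=n-k\ge k/2$ and $t'=n-2k+t\in[2,t]$. Here $n\ge2k'$. After halving $C$, we may therefore assume $n\ge2k$.

By taking $C$ large, we can ensure $k\ge C_1t^3\log k$ for any prescribed constant $C_1$. If $s\le10^{-4}k/t$, apply (a). If $n\ge k^{20t^2}$, apply (d). Otherwise there are two cases:

- If $n\le4k$, then $ks^2/n^2\ge10^{-10}k/t^2\ge C_0t\log(4k)$.
- If $n>4k$, then $ks^2/n^2\ge k/4\ge20C_0t^3\log k$.

In both cases $ks^2/n^2\ge C_0t\log(n/t)$. Finally, $k^2/(8t)\ge C_0tk$, so (b) or (c) applies. ∎
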